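\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\codim}{\operatorname{codim}}
\renewcommand{\le}{\leqslant}
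\renewcommand{\ge}{\geqslant}

\title{On anti-pluricanonical systems of K-semistable Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove effective freeness, injectivity and birationality theorems for anti-pluricanonical systems on K-semistable Fano varieties, and an effective very ampleness theorem in the smooth case. The bounds depend on the ratio of the anticanonical volume to that of projective space, and not on the dimension. The bounds for injectivity and birationality have optimal order.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Let $X$ be a complex Fano variety of dimension $n\ge 2$ with klt singularities, and suppose that $X$ is K-semistable. Then $(-K_X)^n\le (n+1)^n$ by \cite{Fujita,Liu}, so that the numbers
$$
\theta=\frac{(-K_X)^n}{(n+1)^n},\qquad \ell=\log\frac{1}{\theta}
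$$
satisfy $0<\theta\le 1$ and $\ell\ge 0$. Here $\log$ is the natural logarithm.

For 3-folds with canonical Gorenstein singularities, large volume forces a good anticanonical system. Abban, Cheltsov, Dubouloz, Fujita, Kishimoto and Park proved that $-K_X$ is very ample once $(-K_X)^3\ge 14$ \cite[Corollary~1.5]{ACDFKP}; see also \cite[Theorem~3.1]{KLPZ}. Their proof goes through the classification of hyperelliptic Fano 3-folds. We show that the same principle holds for $|-mK_X|$ in all dimensions, with $m$ independent of the dimension.

\begin{maintheorem*}
Let $X$ be a K-semistable Fano variety, and let $r$ be a positive integer such that $rK_X$ is Cartier.
\begin{enumerate}
\item[$(\mathrm{1})$]
The system $|-mrK_X|$ is base-point-free for every integer $m\ge 2\ell+2$, and it defines an injective morphism for every integer $m\ge 4\ell+6$.

\item[$(\mathrm{2})$]
If all points of $X$ have multiplicity at most $\mu$, then $-mrK_X$ is very ample for every integer
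$$
m\ge (2\ell+3)(\ell+\log\mu+2).
$$
In particular, if $X$ is smooth, then $-mK_X$ is very ample for every integer $m\ge 2(\ell+2)^2$.

\item[$(\mathrm{3})$]
The system $|-mK_X|$ defines a birational map for every integer $m>\frac{2}{\theta}-1$, whether or not $mK_X$ is Cartier.
\end{enumerate}
\end{maintheorem*}

The Cartier index of $K_X$ at any point is at most $1/\theta$ by \cite[Theorem~1.5]{XuZhuang}. This gives the following consequence.

\begin{corollary}
\label{corollary:uniform}
Fix $0<\theta_0\le 1$, and set $m=\lfloor 1/\theta_0\rfloor!\cdot\lceil 2(2-\log\theta_0)^2\rceil$. Let $X$ be a K-semistable Fano variety of any dimension $n$ with $(-K_X)^n\ge\theta_0(n+1)^n$. Then $-mK_X$ is Cartier, and $|-mK_X|$ defines an injective morphism, which is an embedding if $X$ is smooth.
\end{corollary}

The ratio $\theta$ stays away from zero as $n\to\infty$ for K-semistable hypersurfaces of fixed degree, for products of a fixed K-semistable Fano variety with projective spaces, and for their quasi-\'etale quotients by groups of bounded order.

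As far as we know, all earlier bounds of this kind depend on $n$. Donaldson and Sun \cite{DonaldsonSun} embedded K\"ahler--Einstein Fano manifolds and their limits by a uniform multiple of $-K_X$, which they found by a compactness argument. Jiang \cite{Jiang} proved the boundedness of K-semistable Fano varieties of fixed dimension and volume bounded below, using the methods of \cite{Birkar}. An explicit multiple, depending on $n$ and $\theta$, follows from \cite{XuZhuang} and \cite{Kollar}. For smooth $X$, the freeness of $|-mK_X|$ follows from \cite{AngehrnSiu} for $m$ quadratic in $n$, from \cite{Han} for $m$ linear in $n$, and from the recent proof of Fujita's freeness conjecture \cite{OpenAI} for $m\ge n$. Castelnuovo--Mumford regularity then gives very ampleness for $m$ of order $n^2$. In positive characteristic, Luo \cite{Luo} obtained effective bounds in terms of the global $F$-signature.

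\begin{remark}
\label{remark:optimal}
The bounds for injectivity and birationality are optimal up to a constant factor. For every $m\ge 2$, there is a K\"ahler--Einstein Fano manifold with $\ell\le 2m+2$ on which $|-mK_X|$ does not separate points (Example~\ref{example:log}). For every $m\ge 1$ and $n\ge 2$, there is a K-semistable Fano $n$-fold with $\theta>\frac{1}{6m+3}$ on which $|-mK_X|$ is not birational (Example~\ref{example:linear}). We do not know whether the bound in $(2)$ can be made linear in $\ell$, or independent of $\mu$. Our constants are too large to recover \cite[Corollary~1.5]{ACDFKP} for $n=3$.
\end{remark}

\begin{remark}
\label{remark:delta}
For an arbitrary Fano variety $X$ with klt singularities, let $\delta(X)$ be its stability threshold, and set
\begin{equation}
\label{equation:theta}
\delta=\min\{1,\delta(X)\},\qquad \theta=\frac{\delta^n(-K_X)^n}{(n+1)^n},\qquad \ell=\log\frac1\theta.
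\end{equation}
Then $X$ is K-semistable if and only if $\delta=1$ \cite{FujitaOdaka,BlumJonsson}. With these $\theta$ and $\ell$, the Main Theorem holds for all Fano varieties, and we prove it in this generality.
\end{remark}

To prove $(1)$, we minimize an exponential sum of vanishing orders of sections of $-krK_X$. For one point on a smooth variety, this sum is, up to normalization, the functional used in \cite{OpenAI}; it is a finite-level analogue of the $H$-invariant of \cite{DervanSzekelyhidi}. The use of the flag variety, the variation of a minimizer along its center, and the Brunn--Minkowski count of exponents are also due to \cite{OpenAI}, and moving to a general point of a center goes back to \cite{AngehrnSiu}. We prove the versions we need, for several points and for klt varieties. The new idea is to follow the minimum $W_k$ as the degree $k$ grows. K-semistability confines $W_k$ to an interval whose endpoints have ratio $O(1/\theta)$, whatever the dimension is. On the other hand, $W_k$ grows exponentially, at an absolute rate, as long as the points are not separated.

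Part $(2)$ follows from $(1)$ because a basis type divisor can have multiplicity almost $n-\ell$ at a smooth point, so that its deficit in the sense of \cite{Helmke} is small. Part $(3)$ combines Gr\"unbaum's inequality with the differentiation of sections at very general points, as in \cite{EKL,FulgerLozovanu}.

\section{Proof of the Main Theorem}
\label{section:proof}

We use the notation \eqref{equation:theta}. Set $H=-rK_X$, $R_k=H^0(X,kH)$ and $h_k=\dim R_k$, so that
\begin{equation}
\label{equation:hk}
h_k\sim\frac{\theta}{n!}\left(\frac{(n+1)rk}{\delta}\right)^n\quad\text{as } k\to\infty.
\end{equation}
Fix $\kappa\in\Z_{>0}$ such that $kH$ is very ample for all $k\ge\kappa$. For a vector $y$, we write $|y|$ for the sum of its coordinates. Inequalities between vectors are coordinatewise, and $t_+=\max\{t,0\}$.

By a valuation we mean a real valuation $v$ of $\C(X)/\C$, possibly trivial, whose log discrepancy $A(v)$ is finite. Its center $c(v)$ is a closed subvariety of $X$. We will use the following known results.

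\begin{enumerate}
\item[(a)] (\cite[Theorem~A]{BlumJonsson}) Let $\epsilon>0$. If $k$ is large enough, then every basis $s_1,\dots,s_{h_k}$ of $R_k$ and every valuation $v$ satisfy
$$
\frac{\delta}{rkh_k}\sum_i v(s_i)\le(1+\epsilon)A(v).
$$

\item[(b)] (\cite[Theorem~D]{BlumJonsson}, \cite[Theorem~1.6]{LiuXu}) One has $\theta\le 1$. For every point $x\in X$, the infimum of $A(v)^n\vol(v)$ over valuations with center $x$ is at most $n^n$.

\item[(c)] (Semicontinuity; see \cite{Ambro}) Let $\mathfrak{a}_t$ be an algebraic family of non-zero ideals on a klt variety $Y$, parametrized by a variety $T$, and let $c>0$. The set of $(t,y)\in T\times Y$ such that $(Y,\mathfrak{a}_t^c)$ is log canonical at $y$ is open.

\item[(d)] (Summation formula \cite{Takagi,JowMiller}; Skoda's theorem \cite[\S~9.6]{Lazarsfeld}) Multiplier ideals on $X$ satisfy
$$
\cJ\big((\mathfrak{a}_1+\dots+\mathfrak{a}_h)^c\big)=\sum_{c_1+\dots+c_h=c}\cJ\big(\mathfrak{a}_1^{c_1}\cdots\mathfrak{a}_h^{c_h}\big),
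\qquad
\cJ\big(\mathfrak{a}^{n+1}\big)\subseteq\mathfrak{a}^2.
$$
\end{enumerate}

Let $\fc=\prod\fb_i^{c_i}$ be a formal product of non-zero ideals with real exponents $c_i\ge 0$, where $\fb_i$ is the base ideal of a subspace of $R_{k_i}$. We put $\deg\fc=r\sum c_ik_i$ and $v(\fc)=\sum c_iv(\fb_i)$.

\begin{lemma}
\label{lemma:vanishing}
Suppose that $\deg\fc<m+1$, and that $mK_X$ is Cartier at distinct points $x_1,\dots,x_q$.
\begin{enumerate}
\item[$(\mathrm{1})$]
If $x_1$ is an isolated zero of $\cJ(\fc)$, then $H^0(X,-mK_X)\to\cO_{X,x_1}(-mK_X)\otimes\cO_X/\cJ(\fc)$ is surjective.
\item[$(\mathrm{2})$]
Suppose that $(X,\fc)$ is log canonical at $x_1$. Suppose also that, for every $j$, either $(X,\fc)$ is not log canonical at $x_j$, or $v(\fc)\ge A(v)$ for some $v$ with center $x_j$. Then some section of $-mK_X$ vanishes at $x_2,\dots,x_q$ and not at $x_1$.
\end{enumerate}
\end{lemma}

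\begin{proof}
Let $\pi\colon Y\to X$ be a log resolution of the ideals $\fb_i$, and let $G$ be the $\R$-divisor on $Y$ defined by $\fc$. Then $P=-(m+1)\pi^*K_X-G$ is nef and big. By Kawamata--Viehweg vanishing, the subsheaf $\mathcal{G}=\pi_*\cO_Y(K_Y+\lceil P\rceil)$ of $\cO_X(-mK_X)$ has $H^1(X,\mathcal{G})=0$. Thus, every section of $\cO_X(-mK_X)/\mathcal{G}$ lifts. Since $\mathcal{G}=\cJ(\fc)\cdot\cO_X(-mK_X)$ wherever $mK_X$ is Cartier, we get $(1)$.

For $(2)$, let $I$ be the ideal of $\{x_1,\dots,x_q\}$, and replace $\fc$ by $\fc^{1-\epsilon}I^\eta$ with $0<\epsilon\ll\eta\ll1$. The degree remains less than $m+1$. The new pair is not klt at any $x_j$, and it is klt in a punctured neighborhood of $x_1$. Now we lift a section of $\cO_X(-mK_X)/\mathcal{G}$ that is a generator at $x_1$ and is zero elsewhere.
\end{proof}

\subsection{Freeness and separation of points}
\label{subsection:points}

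Part $(1)$ of the Main Theorem follows from the cases $q=1$ and $q=2$ of the next result.

\begin{proposition}
\label{proposition:points}
Let $x_1,\dots,x_q$ be distinct points of $X$, and let $m$ be an integer such that
$$
m>\frac1r+2q\left(\ell+\log q+\frac13\right).
$$
Then the evaluation map $R_m\to\C^q$ at these points is surjective.
\end{proposition}

Fix the points $x_1,\dots,x_q$ and a positive integer $N$, which will eventually tend to infinity. Let $\mathbf{v}=(v_1,\dots,v_q)$ be a tuple of valuations with $x_j\in c(v_j)$. For $a\in\R$, set
$$
\cF^aR_k=\left\{s\in R_k\ \Big|\ \frac{v_j(s)}{N}-A(v_j)\ge a\ \text{for all } j\right\},
\qquad
G^a_k=\cF^aR_k/\cF^{>a}R_k,
$$
and
\begin{equation}
\label{equation:W}
W_k(\mathbf{v})=\sum_a e^{-a}\dim G^a_k=\int_{-\infty}^{\infty}e^{-a}\codim\big(\cF^aR_k\big)\,da.
\end{equation}
Let $W_k$ be the infimum of $W_k(\mathbf{v})$ over all such tuples. The next lemma is the only place in this subsection where K-stability enters.

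\begin{lemma}
\label{lemma:bounds}
Fix $\tau>2/r$ and $\epsilon>0$. If $N$ is large enough, then for all $k\ge\tau N$ one has
$$
e^{-1/3}\,\theta\le\frac{W_k}{(eN)^n}\le(1+\epsilon)q.
$$
\end{lemma}

\begin{proof}
By (b), there are valuations $v_j$ with center $x_j$ such that $A(v_j)=n$ and $\vol(v_j)<1+\epsilon$. Write $\mathfrak{a}_t(v_j)$ for the ideal $\{v_j\ge t\}$. Then \eqref{equation:W} gives
$$
W_k\le\sum_je^n\int_0^\infty e^{-t}\dim\big(\cO_X/\mathfrak{a}_{Nt}(v_j)\big)\,dt.
$$
The right hand side does not depend on $k$, and it is asymptotic to $(eN)^n\sum_j\vol(v_j)$. This proves the upper bound.

For the lower bound, put $T=2n+2$ and $g_i=\frac1N(n!\,i/\theta)^{1/n}$. Let $I$ be the largest index such that $g_I\le T$, and set
$$
Q=\sum_{i=1}^Ie^{-g_i},\qquad \omega_i=\frac{e^{-g_i}}{Q}\quad(1\le i\le I).
$$
The number of indices with $g_i\le g$ is $\lfloor\theta N^ng^n/n!\rfloor$. Hence, as $N\to\infty$, we have
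\begin{equation}
\label{equation:gamma}
\frac{Q}{N^n}\to\theta P,\qquad \sum_i\omega_ig_i\to n-\xi,
\end{equation}
where
$$
P=\int_0^T\frac{g^{n-1}e^{-g}}{(n-1)!}\,dg,\qquad \xi=\frac{T^ne^{-T}}{(n-1)!\,P}>0.
$$
The Gamma distribution that appears here has mean and variance $n$. So Chebyshev's inequality gives $P\ge1-\frac{n}{(n+2)^2}\ge\frac78$. Using $(n+1)^n\le en^n$ and $n!\ge\sqrt{2\pi n}\,(n/e)^n$, we get
$$
\xi P\le\frac{\sqrt n\,(2/e)^n}{e\sqrt{2\pi}}\le\frac{1}{e\sqrt{2\pi}}.
$$
Thus $\xi<0.17$ and $-\log P<0.14$, so that $\xi-\log P<\frac13$.

Now take any tuple $\mathbf{v}$, and put $v=v_1$. Let $b_1\le\dots\le b_{h_k}$ be the jumping numbers of the filtration of $R_k$ by $v$. By \eqref{equation:W}, we have $W_k(\mathbf{v})\ge\sum_ie^{A(v)-b_i/N}$. Fix $0<\eta<1$ such that
$$
2(1+\eta)<r\tau,\qquad (1+\eta)^2(n-\xi)<n,
$$
and choose $j_0$ such that (a) holds with $\eta$ in place of $\epsilon$ in all degrees $j\ge j_0$. If $j_0\le j\le k-\kappa$, then multiplication by a section of $(k-j)H$ that does not vanish at $x_1$ embeds $R_j$ into $R_k$ and preserves $v$. So the jumping numbers on $R_j$ occur among the $b_i$, counted with multiplicity, and (a) gives
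\begin{equation}
\label{equation:means}
\frac{b_1+\dots+b_i}{i}\le(1+\eta)\frac{rj}{\delta}A(v)\quad\text{for all } i\le h_j.
\end{equation}
By \eqref{equation:hk}, there is a constant $c$, independent of $N$, $k$ and $\mathbf{v}$, such that for every $i$ one can find $j\ge j_0$ with
$$
h_j\ge i,\qquad \frac{rj}{\delta}\le(1+\eta)\frac{Ng_i}{n+1}+c.
$$
If $i\le I$ and $N$ is large, this $j$ is at most $k-\kappa$. Since $g_1+\dots+g_i\ge\frac{n}{n+1}ig_i$, it follows from \eqref{equation:means} that
$$
\sum_{i'\le i}\frac{b_{i'}}{N}\le A(v)\sum_{i'\le i}\left((1+\eta)^2\frac{g_{i'}}{n}+\frac{2c}{N}\right)\quad\text{for all } i\le I.
$$
The weights $\omega_i$ decrease. Therefore, summation by parts and \eqref{equation:gamma} give
$$
\sum_i\omega_i\frac{b_i}{N}\le A(v)\left(\frac{(1+\eta)^2}{n}\sum_i\omega_ig_i+\frac{2c}{N}\right)\le A(v)
$$
as soon as $N$ exceeds a bound that does not depend on $k$ and $\mathbf{v}$. By Jensen's inequality,
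$$
\log W_k(\mathbf{v})\ge\sum_i\omega_i\left(A(v)-\frac{b_i}{N}-\log\omega_i\right)\ge-\sum_i\omega_i\log\omega_i=\log Q+\sum_i\omega_ig_i.
$$
The last expression equals $\log\big(\theta(eN)^n\big)+\log P-\xi+o(1)$, and the lower bound follows.
\end{proof}

We now study the minimum for a fixed $k\ge\kappa$. Write $h=h_k$. Let $\mathrm{Fl}$ be the projective variety of complete flags $F\colon R_k=F_1\supset\dots\supset F_h\ne0$. Given $F$, let $\fb_i$ be the base ideal of $F_i$, and put
$$
\lambda(v)=\left(\frac{v(\fb_i)}{N}-A(v)\right)_{1\le i\le h}\in\R^h.
$$
For a point $x\in X$, consider the cone
$$
C(F,x)=\big\{a\in\R^h\ \big|\ a\le\lambda(v)\text{ for some valuation $v$ with } x\in c(v)\big\}
$$
and its polar cone $\Pi(F,x)=\{\omega\in\R^h\mid\omega\cdot a\le0\text{ for all }a\in C(F,x)\}$, which lies in $\R^h_{\ge0}$. For a non-zero $\omega\in\R^h_{\ge0}$, set
$$
\fb^\omega=\prod_i\fb_i^{\,\omega_i/(N|\omega|)}.
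$$
Then $\deg\fb^\omega=rk/N$ and $\omega\cdot\lambda(v)=|\omega|\big(v(\fb^\omega)-A(v)\big)$. In particular, $\omega\in\Pi(F,x)$ if and only if $(X,\fb^\omega)$ is log canonical at $x$.

Let $a_1\le\dots\le a_h$ be the jumping numbers of the filtration $\cF$ defined by a tuple $\mathbf{v}$. For dimension reasons, $\min_j\lambda_i(v_j)\le a_i$ for every flag $F$, and equality holds for all $i$ if $F$ refines $\cF$. Hence
\begin{equation}
\label{equation:flags}
W_k=\inf\Big\{\sum_ie^{-a_i}\ \Big|\ F\in\mathrm{Fl},\ a\in C(F,x_1)\cap\dots\cap C(F,x_q)\Big\}.
\end{equation}

\begin{lemma}
\label{lemma:cones}
These cones and the number $W_k$ have the following properties.
\begin{enumerate}
\item[$(\mathrm{1})$] Both $C(F,x)$ and $\Pi(F,x)$ are convex rational polyhedral cones.
\item[$(\mathrm{2})$] For every $a\in\R^h$, the set $\{(F,x)\mid a\in C(F,x)\}$ is Zariski closed in $\mathrm{Fl}\times X$.
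\item[$(\mathrm{3})$] One has $W_k=W_k(\mathbf{v})$ for a tuple of valuations that are monomial on a log resolution of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi\colon Y\to X$ be a log resolution of the ideals $\fb_i$, with simple normal crossing divisor $\sum E_l$. Replacing a valuation $v$ by the monomial valuation with weights $v(E_l)$ preserves all $v(\fb_i)$, does not increase $A(v)$, and does not shrink the center. So it is enough to use monomial valuations in the definition of $C(F,x)$. In particular, $C(F,x)$ lies in the convex cone spanned by $-\R^h_{\ge0}$ and the vectors $\lambda(\ord_{E_l})$ with $x\in\pi(E_l)$.

We claim that these cones coincide. Take numbers $c_l\ge0$, indexed by the divisors with $x\in\pi(E_l)$, and put $A_0=\sum c_lA(E_l)$ and $b_i=\sum c_l\ord_{E_l}(\fb_i)$. It is enough to find $v$ such that
$$
x\in c(v),\qquad A(v)\le A_0,\qquad v(\fb_i)\ge b_i\ \text{ for all } i.
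$$
Monomial valuations with $x\in c(v)$ and bounded log discrepancy form a compact set. Thus, by approximation and scaling, we may assume that all $c_l$ are integers. If all $b_i$ vanish, we take the trivial valuation. Otherwise, let $B$ be the product of the non-zero $b_i$, and let $\mathfrak{d}=\sum_{b_i>0}\fb_i^{B/b_i}$. By (d), the ideal $\cJ(\mathfrak{d}^{A_0/B})$ is a sum of ideals $\cJ(\fc)$, where $\fc=\prod\fb_i^{t_i}$ and $\sum t_ib_i=A_0$. For each such $\fc$, we have
$$
\sum_lc_l\big(\ord_{E_l}(\fc)-A(E_l)\big)=0,
$$
so $(X,\fc)$ is not klt at $x$. Hence $(X,\mathfrak{d}^{A_0/B})$ is not klt at $x$ either. This gives a divisorial valuation $v$ with $x\in c(v)$, $A(v)=A_0$ and $v(\mathfrak{d})\ge B$. It satisfies $v(\fb_i)\ge b_i$, which proves $(1)$.

By $(1)$, we have $a\notin C(F,x)$ if and only if $(X,\fb^\omega)$ is log canonical at $x$ for some rational $\omega\ge0$ with $\omega\cdot a>0$. So $(2)$ follows from (c).

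For $(3)$, take a minimizing sequence in \eqref{equation:flags} along which each $e^{-a_i}$ converges to some $\omega_i\ge0$. For $\epsilon>0$, consider the flags $F$ such that $\bigcap_jC(F,x_j)$ contains the vector $(-\log(\omega_i+\epsilon))_i$. They form a non-empty closed subset of $\mathrm{Fl}$, which shrinks as $\epsilon$ decreases. So some flag $F$ lies in all these subsets. For this flag, $W_k$ is the infimum of the continuous function
$$
\sum_i\max_je^{-\lambda_i(v_j)}
$$
on tuples of monomial valuations on $Y$ with $x_j\in c(v_j)$. Since $\fb_1=\cO_X$, this function is at least $\max_je^{A(v_j)}$, so it attains its infimum. It is also at least $W_k(\mathbf{v})$, which gives $(3)$.
\end{proof}

We also need a count of lattice points whose constant does not depend on the rank of the lattice.

\begin{lemma}
\label{lemma:lattice}
Let $d\ge1$ and $p_0>0$. Let $\Gamma,\Gamma',\Lambda$ be finite subsets of $\Z^d_{\ge0}$ such that $\#\Lambda\ge p_0^d/d!$ and $\Gamma'+\Lambda+\{0,1\}^d\subseteq\Gamma$. Then
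$$
\#\Gamma-\#\Gamma'\ge\frac{p_0}{2(N+p_0+2)}\sum_{\gamma\in\Gamma}\left(2-\frac{|\gamma|}{dN}\right)_+.
$$
\end{lemma}

\begin{proof}
We may assume that $\Gamma\ne\varnothing$. Write $\#\Gamma=\rho^d/d!$ and $\#\Gamma'=(\rho')^d/d!$. If $\Gamma'\ne\varnothing$, the Brunn--Minkowski inequality for $\Gamma'+[0,1]^d$ and $\Lambda+[0,1]^d$ gives $\rho\ge\rho'+p_0$, so that $\#\Gamma/\#\Gamma'\ge1+dp_0/\rho$. Hence, whether or not $\Gamma'$ is empty, we have
\begin{equation}
\label{equation:BM}
\#\Gamma-\#\Gamma'\ge\frac{dp_0}{\rho+dp_0}\,\#\Gamma.
\end{equation}
Let $\Sigma$ be the sum in the statement. Put $U=d(2N+1)$ and $s=\min\{\rho,U\}$. Among the subsets of $\R^d_{\ge0}$ of volume $\#\Gamma$, the simplex $\{|y|\le\rho\}$ maximizes the integral of $(U-|y|)_+$. Thus
$$
dN\Sigma\le\int_{\Gamma+[0,1]^d}(U-|y|)_+\,dy\le\frac{s^d}{d!}\left(U-\frac{ds}{d+1}\right)\le\frac{\rho^{d-1}}{d!}\cdot\frac{(d+1)U^2}{4d}.
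$$
This gives $\rho\Sigma\le2d(N+2)\#\Gamma$. We also have $\Sigma\le2\#\Gamma$, so $(\rho+dp_0)\Sigma\le2d(N+p_0+2)\#\Gamma$. Together with \eqref{equation:BM}, this proves the lemma.
\end{proof}

Fix an integer $l>\kappa^n$, and set $p=\kappa(l+n)$ and $p_0=\kappa(l-\kappa^n)$. The following growth estimate is the main step of the proof.

\begin{proposition}
\label{proposition:growth}
Suppose that no section of $mH$ is non-zero at exactly one of the points $x_1,\dots,x_q$. If $p+\kappa\le k<(m+\frac1r)N$, then
$$
W_{k-p}\le\left(1-\frac{p_0}{2q(N+p_0+2)}\right)W_k.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:cones}, we have $W_k=W_k(\mathbf{v})$, where all $v_j$ are monomial on a log resolution $\pi\colon Y\to X$. Let $a_1\le\dots\le a_h$ be the jumping numbers of the filtration $\cF$ of $R_k$ defined by $\mathbf{v}$, and let $\mathbf{a}=(a_i)$. Put
$$
Z_j=c(v_j),\qquad d_j=\dim Z_j,\qquad J=\{j\mid d_j>0\}.
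$$

\emph{Step 1: initial forms.} Take $j\in J$. Let $S_j$ be the center of $v_j$ on $Y$. For every point $z_j$ of a dense open subset of the smooth locus of $Z_j$, there is a point of $S_j$ over $z_j$ at which $S_j\to Z_j$ is smooth, and which lies only on those components of the normal crossing divisor that contain $S_j$. At this point, we choose local coordinates $y_1,\dots,y_{n-d_j},t_1,\dots,t_{d_j}$ on $Y$ as follows. The equations of the components are among the $y_i$, and the $t_i$ are pull-backs of functions on $X$ that restrict to local coordinates on $Z_j$ at $z_j$. In these coordinates, $v_j$ is given by weights, and all $t_i$ have weight zero.

Trivialize $H$ near $z_j$. Taking the terms of weight $N(a+A(v_j))$ in the Taylor expansion defines a linear map
$$
\ini_j\colon G^a_k\to\C[[y,t]].
$$
Denote its image by $I^a_{j,k}$, and use the same notation in degree $k-p$. For $g\in R_p$, the part of $g$ of weight zero is $g|_{Z_j}\in\C[[t]]$. Multiplication by $g$ maps $G^a_{k-p}$ to $G^a_k$, and
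\begin{equation}
\label{equation:module}
\ini_j(gs)=g|_{Z_j}\cdot\ini_j(s).
\end{equation}
Let $\ord_t$ be the order of a power series in the variables $t$, with $\ord_t(0)=\infty$. For $s\in G^a_k$, put
$$
u(s)=\min\left\{2,\ \min_{j\in J}\frac{\ord_t\big(\ini_j(s)\big)}{d_jN}\right\}.
$$
The sets $\{u\ge c\}$ with $0\le c\le 2$ are subspaces of $G^a_k$. Choose a basis of each $G^a_k$ that is compatible with them, and lift these bases to a basis $s_1,\dots,s_h$ of $R_k$. Let $u_i$ be the value of $u$ on the class of $s_i$. We order the basis so that the pairs $(a_i,u_i)$ are lexicographically non-decreasing.

\emph{Step 2: moving the minimizer.} Let $v_j^\epsilon$ be the monomial valuation obtained from $v_j$ by giving each $t_i$ the weight $\epsilon/d_j$. Its center on $X$ is $z_j$, and $A(v_j^\epsilon)=A(v_j)+\epsilon$. For a sufficiently small rational $\epsilon>0$, the numbers
$$
b_i=a_i+\epsilon(u_i-1)
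$$
are non-decreasing, and $v_j^\epsilon(s_i)/N-A(v_j^\epsilon)\ge b_i$ for all $i$ and all $j\in J$. Indeed, the weights of the terms of $\ini_j(s_i)$ increase by at least $\epsilon Nu_i$, while the $v_j$-weights of all other terms of $s_i$ exceed $N(a_i+A(v_j))$ by a fixed positive amount. Hence the flag $F_i=\langle s_i,\dots,s_h\rangle$ and the vector $\mathbf{b}=(b_i)$ satisfy the condition
\begin{equation}
\label{equation:closed}
F\text{ refines }\cF,\quad\text{and}\quad\mathbf{b}\in C(F,z_j)\text{ for all }j\in J.
\end{equation}

The data $(u_i)$ and $\epsilon$ depend on $z=(z_j)_{j\in J}$, but they take only countably many values. So one value occurs for a Zariski dense set of points $z\in\prod_{j\in J}Z_j$. We fix this value, which fixes $\mathbf{b}$. By Lemma~\ref{lemma:cones}, the condition \eqref{equation:closed} defines a closed subset of $\mathrm{Fl}\times\prod_{j\in J}Z_j$. Its projection to $\prod_{j\in J}Z_j$ is closed and dense, so it contains $(x_j)_{j\in J}$. Thus, there is a flag $F$ that refines $\cF$ and satisfies
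\begin{equation}
\label{equation:b}
\mathbf{b}\in C(F,x_j)\quad\text{for all }j\in J.
\end{equation}

\emph{Step 3: the first variation.} We use the flag $F$ just found. Since it refines $\cF$, we have $\mathbf{a}\le\lambda(v_j)$ for all $1\le j\le q$. By \eqref{equation:flags}, the vector $\mathbf{a}$ minimizes the function $\sum e^{-c_i}$ on the convex cone $C=\bigcap_{j=1}^qC(F,x_j)$. Hence $\omega=(e^{-a_i})$ lies in the polar cone of $C$, and $\omega\cdot\mathbf{a}=0$. All our cones are polyhedral, so
$$
\omega=\omega^1+\dots+\omega^q\quad\text{with}\quad\omega^j\in\Pi(F,x_j).
$$
The numbers $\omega^j\cdot\mathbf{a}$ are non-positive and their sum is zero, so they all vanish.

Suppose that $\omega^j\ne0$, and put $\fc=\fb^{\omega^j}$. Then $\deg\fc<mr+1$, and $(X,\fc)$ is log canonical at $x_j$. For every $j'$, we have $\omega^j\cdot\lambda(v_{j'})\ge\omega^j\cdot\mathbf{a}=0$, that is, $v_{j'}(\fc)\ge A(v_{j'})$. If $j'\notin J$, the center of $v_{j'}$ is $x_{j'}$. Therefore, if $(X,\fc)$ were not log canonical at any of the points $x_{j'}$ with $j'\in J$, then Lemma~\ref{lemma:vanishing} would give a section of $mH$ that is non-zero at $x_j$ and vanishes at the other points. This is excluded. So $\omega^j\in\Pi(F,x_{j'})$ for some $j'\in J$, and \eqref{equation:b} gives $\omega^j\cdot\mathbf{b}\le0$.

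Summing over $j$, we get $\omega\cdot\mathbf{b}\le0=\omega\cdot\mathbf{a}$. This means that $\sum e^{-a_i}(u_i-1)\le0$, or equivalently
\begin{equation}
\label{equation:variation}
\sum_ie^{-a_i}(2-u_i)\ge W_k.
\end{equation}

\emph{Step 4: counting sections.} We return to a point $z$ that gives the chosen numbers $u_i$. Fix $j\in J$, and write $Z=Z_j$ and $d=d_j$. Order the monomials $y^\beta t^\gamma$ first by $|\gamma|$, and then lexicographically by $(\gamma,\beta)$. By the exponent of a non-zero series we mean the exponent of its smallest monomial. Exponents add in products, and the number of exponents of a finite-dimensional space of series is its dimension.

Let $\Lambda\subset\Z^d_{\ge0}$ be the set of exponents of $R_{\kappa l}|_Z\subset\C[[t]]$. In the embedding given by $|\kappa H|$, the variety $Z$ has degree at least $\kappa^d$. So, for general linear forms $f_0,\dots,f_{d+1}$, the functions $f_1/f_0,\dots,f_d/f_0$ are algebraically independent on $Z$, and $f_{d+1}/f_0$ has degree at least $\kappa^d$ over the field that they generate. Hence
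$$
\#\Lambda\ge\sum_{i=0}^{\kappa^d-1}\binom{l-i+d}{d}\ge\frac{p_0^d}{d!}.
$$
Since $\kappa H$ is very ample, the exponents of $R_\kappa|_Z$ include $0$ and the standard basis vectors. Thus, the exponents of $R_p|_Z$ include $\Lambda+\{0,1\}^d$.

For each $\beta$, let $\Gamma_\beta$ and $\Gamma'_\beta$ be the sets of $\gamma$ such that $(\beta,\gamma)$ is an exponent of $I^a_{j,k}$ and of $I^a_{j,k-p}$, respectively. By \eqref{equation:module}, we have $\Gamma'_\beta+\Lambda+\{0,1\}^d\subseteq\Gamma_\beta$. Applying Lemma~\ref{lemma:lattice} and summing over $\beta$, we get
\begin{equation}
\label{equation:drop}
\dim I^a_{j,k}-\dim I^a_{j,k-p}\ge\frac{p_0\,\Sigma^a_j}{2(N+p_0+2)},
\quad\text{where}\quad
\Sigma^a_j=\sum_\beta\sum_{\gamma\in\Gamma_\beta}\left(2-\frac{|\gamma|}{d_jN}\right)_+.
\end{equation}
The number of exponents of $I^a_{j,k}$ with $|\gamma|<cd_jN$ is the codimension of $\{\ord_t\circ\ini_j\ge cd_jN\}$ in $G^a_k$. For $0\le c\le 2$, the intersection of these subspaces over $j\in J$ is $\{u\ge c\}$. Therefore
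\begin{equation}
\label{equation:sum}
\sum_{j\in J}\Sigma^a_j\ge\int_0^2\codim\{u\ge c\}\,dc=\sum_{i\colon a_i=a}(2-u_i).
\end{equation}

Finally, take $g\in R_p$ that does not vanish at any of $x_1,\dots,x_q$. Then $v_j(g)=0$ for all $j$, so multiplication by $g$ embeds $G^a_{k-p}$ into $G^a_k$. By \eqref{equation:module}, it maps the kernel of $\ini_j$ into the kernel of $\ini_j$. Hence $\dim G^a_k-\dim G^a_{k-p}$ is at least the left hand side of \eqref{equation:drop}, for every $j\in J$. Since $\#J\le q$, it follows from \eqref{equation:drop}, \eqref{equation:sum} and \eqref{equation:variation} that
$$
W_k-W_{k-p}\ge\sum_ae^{-a}\big(\dim G^a_k-\dim G^a_{k-p}\big)\ge\frac{p_0\sum_ie^{-a_i}(2-u_i)}{2q(N+p_0+2)}\ge\frac{p_0W_k}{2q(N+p_0+2)}.
$$
This is the required inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:points}]
Suppose that no section of $mH$ is non-zero at exactly one of the points. Fix $\epsilon>0$, and fix $\tau$ with $\frac2r<\tau<m+\frac1r$. For large $N$, we start with the largest integer $k<(m+\frac1r)N$, and apply Proposition~\ref{proposition:growth} repeatedly, as long as the degree stays at least $\tau N$. The number of steps is $(m+\frac1r-\tau)\frac Np+O(1)$. Using Lemma~\ref{lemma:bounds} at both ends and letting $N\to\infty$, we obtain
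$$
e^{-1/3}\,\theta\le(1+\epsilon)\,q\,\exp\left(-\frac{p_0}{p}\cdot\frac{m+\frac1r-\tau}{2q}\right).
$$
Now let $\epsilon\to0$, $\tau\to\frac2r$ and $l\to\infty$, so that $p_0/p\to1$. We get $m-\frac1r\le2q(\ell+\log q+\frac13)$, which contradicts the assumption.

Hence some section of $mH$ is non-zero at exactly one of the points. By induction on $q$, the evaluation map at the remaining $q-1$ points is surjective, and the proposition follows.
\end{proof}

Since $1+\frac23<2$ and $1+4\log2+\frac43<6$, part $(1)$ of the Main Theorem is proved.

\subsubsection{Optimality of the logarithmic bound}
We place a double cover of a projective space inside a Fano manifold of large volume, using the Casagrande--Druel varieties studied in \cite{CDFKM,Mallory}.

\begin{example}
\label{example:log}
Fix $m\ge2$, and put $n=2m+1$. Let $R$ and $B'$ be general hypersurfaces in $\PP^{2m}$ of degrees $2m+2$ and $2m-2$. Let $Z\to\PP^{2m}$ be the double cover branched over $R$, and let $M$ and $B$ be the pull-backs of a hyperplane and of $B'$. Put $L=(m-1)M$ and $t=\frac{m}{m-1}$. Then $-K_Z\sim mM\sim_{\mathbb{Q}}tL$ and $B\sim2L$. Let $X$ be the blowup of $\PP(\cO_Z\oplus\cO_Z(L))$ along the copy of $B$ in a positive section. By \cite[Theorem~1.1 and \S~3]{Mallory}, this is a smooth Fano $n$-fold with
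$$
(-K_X)^n=\frac{2\big(t^n-(t-1)^n\big)}{t^{n-1}}(-K_Z)^{n-1}\ge4m^{2m},
$$
and it is K-polystable if and only if $(Z,cB)$ is K-polystable, where
$$
c=\frac{t^{n+1}-(t-1)^{n+1}-(n+1)(t-1)^n}{2(n+1)\big(t^n-(t-1)^n\big)}\in\Big(0,\frac12\Big).
$$
Write $\frac12R+cB'=s\Delta$ with $\Delta\sim_{\mathbb{Q}}-K_{\PP^{2m}}$. Then $\frac12<s<1$, so $(\PP^{2m},\Delta)$ is klt. For every prime divisor $E$ over $\PP^{2m}$, the K-semistability of $\PP^{2m}$ gives
$$
A_{\PP^{2m},s\Delta}(E)>(1-s)A_{\PP^{2m}}(E)\ge(1-s)S\big(-K_{\PP^{2m}};E\big)=S\big(-K_{\PP^{2m}}-s\Delta;E\big),
$$
where $S$ denotes the expected vanishing order. Thus $(\PP^{2m},s\Delta)$ is K-stable, and its double cover $(Z,cB)$ is K-polystable by \cite[Theorem~1.2]{LiuZhu}. So $X$ is K-polystable, and hence K\"ahler--Einstein. Moreover,
$$
\frac1\theta\le\frac{(2m+2)^{2m+1}}{4m^{2m}}\le\frac{m+1}{2}\,4^me^2\le e^{2m+2}.
$$
The negative section is a copy of $Z$ in $X$ with $-K_X|_Z\sim-K_Z-L\sim M$. All sections of $mM$ are pulled back from $\PP^{2m}$. Hence $|-mK_X|$ does not separate points, although $\ell\le2m+2$.
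\end{example}

\subsection{Very ampleness}
\label{subsection:very-ample}

We now prove part $(2)$ of the Main Theorem. The assumption on $m$ implies that $m\ge4\ell+6$, so $|mH|$ defines an injective morphism. It remains to separate tangent vectors.

\begin{proposition}
\label{proposition:jets}
Let $x\in X$ be a point of multiplicity at most $\mu$. If $m\ge(2\ell+3)(\ell+\log\mu+2)$, then the map $R_m\to\cO_X(mH)\otimes\cO_X/\fm_x^2$ is surjective.
\end{proposition}

\begin{proof}
Choose a basis $s_1,\dots,s_{h_k}$ of $R_k$ compatible with the $\fm_x$-adic filtration, and let $o_1\le\dots\le o_{h_k}$ be the orders of its elements. There is a constant $c$, independent of $k$, such that
$$
i\le\dim\big(\cO_X/\fm_x^{o_i+1}\big)\le\frac{\mu(o_i+c)^n}{n!}.
$$
So the mean of the $o_i$ is at least $\frac{n}{n+1}(n!\,h_k/\mu)^{1/n}-c$. By \eqref{equation:hk}, we get
$$
\liminf_{k\to\infty}\frac{\delta}{rkh_k}\sum_io_i\ge n\left(\frac\theta\mu\right)^{1/n}\ge n-\ell-\log\mu.
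$$
Put $t=\ell+\log\mu+2$. Take a small $\epsilon>0$, then a large $k$, and set
$$
\gamma=\frac{(1-\epsilon)\delta}{rkh_k},\qquad D=\gamma\sum_i\operatorname{div}(s_i).
$$
Then $\gamma\sum o_i+t\ge n+1$, and $(X,D)$ is klt by (a).

Let $m_0=\lceil2\ell+2\rceil$. By part $(1)$, the system $|m_0H|$ defines a morphism, which is finite because $H$ is ample. So the base ideal $\fb\subseteq\fm_x$ of the sections of $m_0H$ vanishing at $x$ has finitely many zeros. Put
$$
\fc=\fb^t\prod_i\cO_X\big(-\operatorname{div}(s_i)\big)^\gamma.
$$
Then $\deg\fc=rm_0t+(1-\epsilon)\delta<rm+1$, and $\cJ(\fc)$ has finitely many zeros. By (d), we have $\cJ(\fc)\subseteq\cJ(\fm_x^{n+1})\subseteq\fm_x^2$. The proposition now follows from Lemma~\ref{lemma:vanishing}.
\end{proof}

\subsection{Birationality}
\label{subsection:birational}

The proof of part $(3)$ is independent of the previous two subsections. We recall Gr\"unbaum's inequality \cite{Grunbaum}: a closed half-space that contains the barycenter of a convex body in $\R^n$ contains at least the fraction $(\frac{n}{n+1})^n$ of its volume.

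\begin{lemma}
\label{lemma:convex}
Let $\Delta\subset\R^n_{\ge0}$ be a convex body of volume $\theta(n+1)^n/n!$ whose barycenter $b$ satisfies $|b|\le n$. If $0<\eta<\theta$ and $\eta\le\frac{n}{n+1}$, then $\Delta$ contains a point all of whose coordinates exceed $\eta$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{y\in\R^n_{\ge0}\mid|y|\le n\}$. Gr\"unbaum's inequality gives $\vol(\Delta\cap\Sigma)\ge\theta\vol(\Sigma)$. If the assertion fails, a hyperplane separates $\Delta$ from $(\eta,\infty)^n$. So there is $w\in\R^n_{\ge0}$ such that $|w|=1$ and $w\cdot y\le\eta$ on $\Delta$. By the Brunn--Minkowski inequality, the function
$$
f(t)=\left(\frac{\vol\big(\Sigma\cap\{w\cdot y\ge t\}\big)}{\vol(\Sigma)}\right)^{1/n}
$$
is concave where it is positive. We have $f(0)=1$. All coordinates of the barycenter of $\Sigma$ equal $\frac{n}{n+1}$, so Gr\"unbaum's inequality gives $f(\frac{n}{n+1})\ge\frac{n}{n+1}$. Hence $f(\eta)\ge1-\frac\eta n$, and
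$$
\theta\le1-f(\eta)^n\le1-\left(1-\frac\eta n\right)^n\le\eta,
$$
which is a contradiction.
\end{proof}

Let $\prec$ be the order on $\Z^n_{\ge0}$ that compares vectors first by the sum of their coordinates and then lexicographically. Given a smooth point $x\in X$ and analytic coordinates centered at $x$, let $\nu_x(s)$ be the smallest exponent in the Taylor expansion of a non-zero section $s$.

\begin{corollary}
\label{corollary:section}
Let $\eta$ be as in Lemma~\ref{lemma:convex}. Then there are $k\ge1$ and $s\in R_k\setminus\{0\}$ such that all coordinates of $\nu_x(s)$ exceed $\eta rk$.
\end{corollary}

\begin{proof}
The closure $\Delta_x$ of the set of all vectors $\nu_x(s)/(rk)$ is, up to a unimodular transformation, an infinitesimal Okounkov body of $-K_X$. It is a convex body of volume $(-K_X)^n/n!$, and the sets $\nu_x(R_k\setminus\{0\})/(rk)$ become equidistributed in it \cite{LazarsfeldMustata,BlumJonsson}. Apply (a) to $v=\ord_x$ and to a basis with distinct values of $\nu_x$. We see that the barycenter $b$ of $\delta\Delta_x$ satisfies $|b|\le n$. So Lemma~\ref{lemma:convex} applies to $\delta\Delta_x$, and the assertion follows since $\delta\le1$.
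\end{proof}

\begin{proposition}
\label{proposition:birational}
If $m+1>2/\theta$, then $|-mK_X|$ defines a birational map.
\end{proposition}

\begin{proof}
Suppose not. Then there are disjoint coordinate balls $U$ and $U'$ in the smooth locus of $X$ and a biholomorphism $\sigma\colon U\to U'$ with the following property: a section of $-mK_X$ vanishes at $x\in U$ if and only if it vanishes at $\sigma(x)$. This is obvious if $|-mK_X|$ is empty. Otherwise, the map $\phi$ given by $|-mK_X|$ is a submersion onto its image near two distinct points of a general fiber, and we choose $\sigma$ such that $\phi\circ\sigma=\phi$.

Trivialize $H$ on $U$ and $U'$, and use $\sigma$ to transport the coordinates from $U$ to $U'$. For $x\in U$, set
$$
\Gamma_k(x)=\Big\{\min\nolimits_\prec\big\{\nu_x(s),\nu_{\sigma(x)}(s)\big\}\ \Big|\ s\in R_k\setminus\{0\}\Big\}.
$$
A basis of $R_k$ gives two holomorphic maps $f_1,f_2\colon U\to\C^{h_k}$, by restriction to $U$ and to $U'$. We have $\beta\notin\Gamma_k(x)$ if and only if both vectors $\partial^\beta f_j(x)$ lie in the span of the vectors $\partial^\gamma f_1(x)$ and $\partial^\gamma f_2(x)$ with $\gamma\prec\beta$. Choose $x$ outside a countable union of proper analytic subsets, so that all finite collections of such derivatives, for all $k$, have their generic rank at $x$. Then $\beta\notin\Gamma_k(x)$ if and only if such linear relations hold over the field of meromorphic functions on $U$. Differentiating these relations, we see that $\beta\notin\Gamma_k(x)$ implies $\beta'\notin\Gamma_k(x)$ for all $\beta'\ge\beta$. In other words, for $\alpha,\beta\in\Z^n_{\ge0}$, we have
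\begin{equation}
\label{equation:down}
\beta\in\Gamma_k(x)\ \text{ and }\ \alpha\le\beta\quad\Longrightarrow\quad\alpha\in\Gamma_k(x).
\end{equation}

Put $\eta=\frac{2}{m+1}$. Then $\eta<\theta\le1$, so $m\ge2$ and $\eta\le\frac23\le\frac{n}{n+1}$. Apply Corollary~\ref{corollary:section} at $x$ and at $\sigma(x)$, and pass to powers of the resulting sections. We obtain $s',s''\in R_k$ and an integer $N>\eta rk$ such that
$$
\nu_x(s')\ge\alpha,\qquad\nu_{\sigma(x)}(s'')\ge\alpha,\qquad\text{where }\alpha=(N,\dots,N).
$$
Both $\nu_x(s's'')$ and $\nu_{\sigma(x)}(s's'')$ are at least $\alpha$, so $\alpha\in\Gamma_{2k}(x)$ by \eqref{equation:down}. Thus, there are a section $s\in R_{2k}$ and a labeling $\{x_1,x_2\}=\{x,\sigma(x)\}$ such that $\nu_{x_1}(s)=\alpha$ and $\nu_{x_2}(s)\succeq\alpha$.

The divisor $D=\frac1N\operatorname{div}(s)$ has multiplicity at least $n$ at both points, and its degree is $2rk/N<m+1$. Rescaling the coordinates $z$ at $x_1$, we can degenerate $s$ to its homogeneous part of lowest degree, and then to the monomial $(z_1\cdots z_n)^N$. So $(X,D)$ is log canonical at $x_1$, by the semicontinuity of log canonical thresholds. Now Lemma~\ref{lemma:vanishing}, applied with the valuations $\ord_{x_1}$ and $\ord_{x_2}$, gives a section of $-mK_X$ that vanishes at $x_2$ and not at $x_1$. This contradicts the choice of $\sigma$.
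\end{proof}

All three parts of the Main Theorem are now proved.

\subsubsection{Optimality of the linear bound}
Cyclic quotients show that the order $1/\theta$ in part $(3)$ is needed in every dimension.

\begin{example}
\label{example:linear}
Fix $m\ge1$ and $n\ge2$, and put $k=2m+1$. Let $S$ be the quotient of $\PP^1\times\PP^1$ by the automorphism $(u,v)\mapsto(\zeta u,\zeta v)$, where $\zeta$ is a primitive $k$-th root of unity. The quotient map is \'etale in codimension one, so $X=S\times\PP^{n-2}$ is a K-semistable Fano variety by \cite[Theorem~1.2]{LiuZhu}. We have
$$
\theta=\frac{4n(n-1)^{n-1}}{k(n+1)^n}\ge\frac{8}{3e^2k}>\frac{1}{6m+3}.
$$
The space $H^0(S,-mK_S)$ is spanned by the tensors $u^av^b(u\partial_u\wedge v\partial_v)^m$ such that $-m\le a,b\le m$ and $k$ divides $a+b$. This forces $a+b=0$. Hence $|-mK_S|$ maps $S$ to a curve, and the map given by $|-mK_X|$ is not even generically finite.
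\end{example}

\begin{thebibliography}{99}

\bibitem{ACDFKP}
H.~Abban, I.~Cheltsov, A.~Dubouloz, K.~Fujita, T.~Kishimoto, J.~Park, \emph{On K-stability of singular hyperelliptic Fano 3-folds}, arXiv preprint, February 2026.

\bibitem{Ambro}
F.~Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016), 4418--4448.

\bibitem{AngehrnSiu}
U.~Angehrn, Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem{Birkar}
C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019), 345--463.

\bibitem{BlumJonsson}
H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

\bibitem{CDFKM}
I.~Cheltsov, T.~Duarte Guerreiro, K.~Fujita, I.~Krylov, J.~Martinez-Garcia, \emph{K-stability of Casagrande--Druel varieties}, arXiv:2309.12522.

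\bibitem{DervanSzekelyhidi}
R.~Dervan, G.~Sz\'ekelyhidi, \emph{The K\"ahler--Ricci flow and optimal degenerations}, J. Differential Geom. \textbf{116} (2020), 187--203.

\bibitem{DonaldsonSun}
S.~Donaldson, S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014), 63--106.

\bibitem{EKL}
L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem{Fujita}
K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. \textbf{140} (2018), 391--414.

\bibitem{FujitaOdaka}
K.~Fujita, Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018), 511--521.

\bibitem{FulgerLozovanu}
M.~Fulger, V.~Lozovanu, \emph{Infinitesimal successive minima, partial jets and convex geometry}, arXiv:2503.11042.

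\bibitem{Grunbaum}
B.~Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960), 1257--1261.

\bibitem{Han}
J.~Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem{Helmke}
S.~Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997), 201--216.

\bibitem{Jiang}
C.~Jiang, \emph{Boundedness of $\mathbb{Q}$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1235--1248.

\bibitem{JowMiller}
S.-Y.~Jow, E.~Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. \textbf{15} (2008), 359--373.

\bibitem{KLPZ}
A.-S.~Kaloghiros, Y.~Liu, A.~Petracci, J.~Zhao, \emph{The boundary of K-moduli of prime Fano threefolds of genus twelve}, arXiv:2603.29827.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993), 595--605.

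\bibitem{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{LazarsfeldMustata}
R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem{Liu}
Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. \textbf{154} (2018), 1131--1158.

\bibitem{LiuXu}
Y.~Liu, C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019), 2029--2073.

\bibitem{LiuZhu}
Y.~Liu, Z.~Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. \textbf{33} (2022), 2250007.

\bibitem{Luo}
H.~Luo, \emph{Effective boundedness of Fano varieties from global $F$-signature}, arXiv:2612.27458.

\bibitem{Mallory}
D.~Mallory, \emph{On the K-stability of blow-ups of projective bundles}, arXiv:2412.11028.

\bibitem{OpenAI}
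OpenAI, \emph{Fujita's freeness conjecture}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{Takagi}
S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem{XuZhuang}
C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\end{thebibliography}

\end{document}
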